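\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\E}{\mathbb E}
\newcommand{\Next}{\mathrm{Next}}
\newcommand{\avg}{\operatorname{avg}}

\title{Level-$d$ Sum-of-Squares Requires $N^{d-2}$ Time\\
on Multitape Turing Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $d$-th level of the sum-of-squares (SoS, or Lasserre) hierarchy is a
semidefinite program of size $N^{O(d)}$. We prove, without any complexity
assumption, that an exponent linear in $d$ is necessary. For all $d\ge4$ and
$\epsilon>0$, feasibility of the level-$d$ relaxation of a 3-CNF formula of
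size $N$ cannot be decided in time $O(N^{d-2-\epsilon})$ by a deterministic
multitape Turing machine. This remains true under the promise that the formula
either has a resolution refutation of width $d$ or survives $N^{\Omega(1)}$
levels of the hierarchy.

The construction has two further consequences. Approximating the SoS degree or
the resolution width of a formula within a factor $N^{1/14}$ is
$\mathsf{EXPTIME}$-hard. Also, automating the SoS proof system is
$\mathsf{NP}$-hard, a case left open by de~Rezende et al.\ (STOC 2021).
\end{abstract}

\section{Introduction}\label{sec:intro}
Hierarchies of convex relaxations buy strength with time: every additional
level multiplies the size of the program by a polynomial. It is natural to ask
whether some algorithm could learn the verdict of a relaxation without paying
for its size. In this paper, we show that for the sum-of-squares hierarchy no
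deterministic algorithm can.

The hierarchy is due to Lasserre and Parrilo~\cite{Las01,Par00}. For a CNF
formula, its $d$-th level asks for a linear functional on polynomials of degree
$2d$ that behaves like an expectation over satisfying assignments. If there is
none, the formula is refuted. Up to a change of level, this test subsumes
bounded-width resolution, the Sherali--Adams hierarchy and polynomial calculus
over the reals~\cite{Ber18}. Leaving aside questions of numerical
precision~\cite{OD17}, it takes time $N^{O(d)}$.

\paragraph*{Lower bounds.}
Most lower bounds for SoS concern the level needed for a particular family of
formulas. Lauria and Nordstr\"om~\cite{LN17}, following~\cite{ALN16}, showed
that formulas refutable at level $d$ may need refutations of size
$N^{\Omega(d)}$. This limits algorithms that print a refutation, but not
algorithms that only decide whether one exists.

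For decision problems, unconditional bounds come from the time hierarchy
theorem, a method that goes back to Adachi, Iwata and Kasai~\cite{AIK84}.
Berkholz~\cite{Ber12} used it to show that refutability in resolution width
$d$ cannot be decided in time $O(N^{(d-3)/12})$, and that the problem is
$\mathsf{EXPTIME}$-complete when $d$ is part of the input. This year, bounds
of $n^{\Omega(k)}$~\cite{OAI26} and $n^{k-1-\epsilon}$~\cite{WL26} were proved
for $k$-dimensional Weisfeiler--Leman equivalence, which is closely tied to
Sherali--Adams relaxations of graph isomorphism~\cite{AM13}. These statements
concern one exact dimension. They do not directly transfer to SoS, which is
known to match Weisfeiler--Leman only up to a constant factor in the
level~\cite{AO18}.

Our starting point is the quadratic lower bound of Balasubramanian and
Majumdar~\cite{BM26} for pushdown reachability. They describe a computation of
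length $T$ by a small system of equations over addresses of only
$\log T+O(1)$ bits. They then cut the addresses into blocks, so that the
instance they build is exponential only in the length of one block.

A separate line of work studies proof search. A proof system is
\emph{automatable} if refutations can be found in time polynomial in the size
of the formula and of its shortest refutation. Automating is
$\mathsf{NP}$-hard for resolution~\cite{AM20}, for cutting
planes~\cite{GKMP20}, and for Nullstellensatz, polynomial calculus and
Sherali--Adams~\cite{dR21}. The last paper leaves SoS open. Its lower bounds
come from the pigeonhole principle, which is easy for SoS.

\paragraph*{Our results.}
We prove that the exponent has to grow linearly with the level.

\begin{theorem}[Lower Bound for a Fixed Level]\label{thm:fixed}
Let $d\ge4$ and $\epsilon>0$. No deterministic multitape Turing machine
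running in time $O(N^{d-2-\epsilon})$ decides whether the level-$d$ SoS
relaxation of a 3-CNF formula with $N$ clauses is feasible. The same holds for
deciding whether the formula has a resolution refutation of width $d$.
\end{theorem}

We know of no earlier unconditional super-linear bound for the first problem.
For the second, the theorem raises the exponent of~\cite{Ber12} from
$(d-3)/12$ to $d-2$. Our reduction creates a large gap, and this gives the
next result.

\begin{theorem}[Hardness of Approximation]\label{thm:approx}
It is $\mathsf{EXPTIME}$-hard to approximate the least infeasible SoS level of
a 3-CNF formula, or its least resolution width, within a factor $N^{1/14}$.
\end{theorem}

Applied to a satisfiability instance instead of a long computation, the same
construction settles the question of automatability.

\begin{theorem}[Hardness of Proof Search]\label{thm:auto}
SoS is not automatable unless $\mathsf P=\mathsf{NP}$.
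\end{theorem}

\paragraph*{Proof Idea: From Turing machines to small formulas.}
We use the equations of~\cite{BM26} and cut each address into $k=d-2$ blocks.
The machine rejects exactly when a certain initial position lies in a set of
positions that is closed under two successor rules. Our formula says that such
a set can be written into a small number of \emph{slots}, where each slot
points to slots that hold its successors. Each clause concerns only one block,
so the formula has size about $T^{1/k}$.

If the machine accepts, there is no closed set. Resolution proves this by
following pointers while remembering one slot, which takes width $k+2$. If the
machine rejects, a closed set exists, but it is typically far too large for
the slots. Our main task is to show that SoS cannot detect this shortage of
space, even though SoS can count.

We let a position occupy many slots, and we mark one of them as the target of
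all pointers to it. If a position is absent, we formally give it one marked
copy and \emph{minus one} unmarked copies. The result is a signed distribution
that satisfies all clauses. A polynomial can see the negative count of a
position only by following pointers from a nearby position that is present. We
therefore average over many choices of the counts, in such a way that each
position near a present one has a fair chance of occurring in large numbers.
These terms outweigh the negative ones.

Several ingredients are borrowed. Formulas with slots and pointers are modelled
on~\cite{AM20}, and the passage from degree to size is the block lifting
of~\cite{dR21}. The signed distribution is a multi-valued form of Grigoriev's
knapsack functional~\cite{Gri01}. The reduction to almost symmetric
polynomials is from~\cite{RSST18,Pot19}. Absorbing a negative boundary term by
a polynomial inequality resembles Potechin's bound for the ordering
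principle~\cite{Pot20}, and interpolation at squares appears in~\cite{Spa08}.
We do not need the progression-free encoding of~\cite{BM26}, because the slots
already keep the blocks of an address together.

\paragraph*{Conditional bounds and fine-grained complexity.}
Since $O(k)$ levels decide whether a graph has a $k$-clique, a bound of
$N^{\Omega(d)}$ used to follow from the exponential time hypothesis. That
hypothesis has been refuted (see the references in~\cite{BM26}).
Theorems~\ref{thm:fixed} and~\ref{thm:approx} rest on no hypothesis.

\section{Preliminaries}\label{sec:prelims}
In this section, we define resolution and the SoS relaxation, and state the
main theorem.

A \emph{3-CNF formula} has at most three literals per clause, and its
\emph{size} is its number of clauses. A \emph{resolution refutation} derives
the empty clause by inferring $C\vee C'$ from $C\vee v$ and $C'\vee\neg v$,
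and by adding literals to clauses (weakening). Its \emph{width} is the largest
number of literals in any of its clauses.

We identify real functions of Boolean variables with multilinear polynomials.
For a clause $C$, let $\chi_C$ be the indicator function of the assignments
that falsify $C$. It has degree at most $|C|$.

\begin{definition}[SoS relaxation]
A \emph{level-$d$ pseudo-expectation} for a formula $F$ is a linear functional
$\pE$ on the polynomials of degree at most $2d$ such that
\begin{itemize}
\item $\pE[1]=1$;
\item $\pE[f^2]\ge0$ whenever $\deg f\le d$;
\item $\pE[\chi_Cf]=0$ for every clause $C$ of $F$, whenever
$\deg f\le 2d-|C|$.
\end{itemize}
Level $d$ is \emph{feasible} for $F$ if such a functional exists.
\end{definition}

Feasibility of a level implies feasibility of all lower levels. The next lemma
is standard.

\begin{lemma}\label{lem:width}
If $F$ has a resolution refutation of width $d$, then level $d$ is infeasible.
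\end{lemma}
\begin{proof}
Suppose $\pE$ exists. We show that $\pE[\chi_C]=0$ for every clause $C$ of the
refutation. This holds for the clauses of $F$. If it holds for $C_1$, then
$\pE[\chi_{C_1}^2]=0$, and so $\pE[\chi_{C_1}\chi_C]=0$ by Cauchy--Schwarz.
Now $\chi_C=\chi_{C_1}\chi_C+\chi_{C_2}\chi_C$ if $C$ is a resolvent of $C_1$
and $C_2$, and $\chi_C=\chi_{C_1}\chi_C$ if $C$ is a weakening of $C_1$. For
the empty clause we get $\pE[1]=0$, a contradiction.
\end{proof}

\begin{theorem}[Main Theorem]\label{thm:main}
For all $d\ge4$ and $\epsilon>0$ there is $\delta>0$ such that no
deterministic multitape Turing machine running in time $O(N^{d-2-\epsilon})$
distinguishes the following two cases, for all 3-CNF formulas $F$ of
sufficiently large size $N$:
\begin{enumerate}
\item $F$ has a resolution refutation of width $d$;
\item level $\lfloor N^\delta\rfloor$ is feasible for $F$.
\end{enumerate}
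\end{theorem}

By Lemma~\ref{lem:width}, an algorithm for either problem of
Theorem~\ref{thm:fixed} distinguishes these cases. Hence
Theorem~\ref{thm:main} implies Theorem~\ref{thm:fixed}.

\begin{remark}
Sherali--Adams and polynomial calculus over the reals simulate width $d$ in
degree $d+1$, and SoS simulates both with at most twice the
degree~\cite{ALN16,Ber18}. So the same bound holds for refutability in degree
$d+1$ in these systems. Also, a Turing machine simulates $t\ge N$ steps of a
RAM with logarithmic word size in time $t^{2+o(1)}$. Hence the bounds hold on
such RAMs with $(d-2)/2$ in place of $d-2$.
\end{remark}

Section~\ref{sec:block} turns computations into \emph{block systems}.
Section~\ref{sec:formula} turns block systems into formulas and constructs the
narrow refutations. Section~\ref{sec:pe} constructs the pseudo-expectations.
Section~\ref{sec:fin} combines these steps and proves the theorems.

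\section{From Turing Machines to Block Systems}\label{sec:block}
We first recall the simulation of~\cite{BM26}, and then put it in a form that
treats the blocks of an address separately.

\subsection{Relation Programs}
A \emph{relation program} $\Pi$ over $H$ bits has finitely many variables,
whose number is $|\Pi|$. Each variable $A$ has one equation, whose right-hand
side is one of
\[
\top,\qquad\bot,\qquad[u_j=c],\qquad A_1\vee A_2,\qquad A_1\wedge A_2,\qquad
A_1\langle j\leftarrow c\rangle .
\]
Variables denote subsets of $\{0,1\}^H$. The six forms denote the full set,
the empty set, the strings whose $j$-th bit is $c$, union, intersection, and
the strings that lie in $A_1$ once their $j$-th bit is overwritten by $c$. We
write $\sem A$ for the value of $A$ in the least solution. It is reached by
starting with empty sets and applying all equations in rounds.

\begin{theorem}[{\cite[Sections 3 and 4]{BM26}}]\label{thm:bm}
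Let $\mathcal M$ be a deterministic multitape Turing machine with running time
$T=T(m)\ge m$, and let $H=\lceil\log_2(8T)\rceil$. From $T$ and an input of
length $m$, one can compute a relation program $\Pi$ over $H$ bits and a
variable $R$ such that $\mathcal M$ accepts iff $0^H\in\sem R$. The size of
$\Pi$ is $O(mH)+\mathrm{poly}(H)$, and the time to compute it is a fixed
polynomial in this bound.
\end{theorem}

\subsection{Block Systems}
\begin{definition}[Block system]
A \emph{block system} with $k$ blocks consists of finite sets $Q$ of
\emph{controls} and $Z$ of \emph{block values}, and an initial position
$s_0=(q_0,z^0)\in Q\times Z^k$. For each $q\in Q$, it has two sets
$\Next_1(q),\Next_2(q)\subseteq Q$ of size at most two, and partial maps
$h_{q,1},\dots,h_{q,k}$ from $Z$ to $Z$.

A \emph{position} is a pair $(q,z)\in Q\times Z^k$. For $b\in\{1,2\}$, its
\emph{$b$-successors} are the positions
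\[
\big(q',(h_{q,1}(z_1),\dots,h_{q,k}(z_k))\big)\qquad\text{with }
q'\in\Next_b(q).
\]
It has no successors if some $h_{q,i}(z_i)$ is undefined.
\end{definition}

A set $S$ of positions is \emph{closed} if it contains $s_0$ and every member
has both a 1-successor and a 2-successor in $S$. A \emph{losing sequence} is a
sequence of positions that contains $s_0$ and in which, for each member, there
is a $b$ such that all its $b$-successors occur earlier.

\begin{lemma}\label{lem:block}
Let $R$ be a variable of a relation program $\Pi$ over $H$ bits, and let
$k\le H$. There is a block system with $k$ blocks, $|Q|=|\Pi|$ and
$|Z|=2^{\lceil H/k\rceil}$ that has a losing sequence if $0^H\in\sem R$, and a
closed set otherwise.
\end{lemma}
\begin{proof}
Add unused bits until $k$ divides $H$, and cut the strings into $k$ equal
blocks. The controls are the variables of $\Pi$, and $s_0=(R,0^H)$. All maps
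are the identity, except as shown in the last column below.
\[
\begin{array}{l|c|c|l}
\text{equation of }A&\Next_1(A)&\Next_2(A)&\text{map on the block of bit }j\\
\hline
\top&\emptyset&\emptyset&\\
\bot&\{A\}&\{A\}&\\
{[u_j=c]}&\{A\}&\{A\}&\text{undefined if bit $j$ is $c$}\\
A_1\vee A_2&\{A_1\}&\{A_2\}&\\
A_1\wedge A_2&\{A_1,A_2\}&\{A_1,A_2\}&\\
A_1\langle j\leftarrow c\rangle&\{A_1\}&\{A_1\}&\text{sets bit $j$ to $c$}
\end{array}
\]
Call $(A,u)$ true if $u\in\sem A$. By the table, if a position becomes true in
some round, then for some $b$ all its $b$-successors became true in earlier
rounds. So if $s_0$ is true, the true positions listed by round form a losing
sequence. The table also shows that a false position has a false 1-successor
and a false 2-successor. So if $s_0$ is false, the false positions form a
closed set.
\end{proof}

\paragraph*{Slowing down.}
We will need branching to be rare. To \emph{slow a system down by $r$},
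replace each control $q$ by the controls $(q,0),\dots,(q,r)$. For $j<r$, the
control $(q,j)$ has identity maps and $\Next_1=\Next_2=\{(q,j+1)\}$. The
control $(q,r)$ has the maps of $q$ and the sets $\Next_b(q)\times\{0\}$. The
initial control is $(q_0,0)$. If we replace each position by its $r+1$ copies,
in decreasing order of $j$, then closed sets become closed sets and losing
sequences become losing sequences.

\section{From Block Systems to Formulas}\label{sec:formula}
Fix a block system and a number $\Lambda$ of slots. We construct a formula $F$
whose variables are partitioned into \emph{groups}. The groups are needed only
for Theorem~\ref{thm:auto}.

\begin{theorem}\label{thm:formula}
The formula $F$ is a 3-CNF formula of size $O(k\Lambda^2|Q||Z|)$. If the
system has a losing sequence of length $L$, then $F$ has a resolution
refutation of width $k+2$ with $O(k\Lambda^2L)$ clauses, each of which
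mentions at most three groups.
\end{theorem}

\subsection{Part 1: The Formula}
For each slot $\lambda\in\{1,\dots,\Lambda\}$ there are variables
$c_{\lambda,q}$ and $y_{\lambda,i,a}$, where $q\in Q$, $1\le i\le k$ and
$a\in Z$. They say that the slot holds a position with control $q$, and with
$i$-th block $a$, respectively.

A \emph{request} $\rho$ is either a triple $(\lambda,q,b)$ or the special
\emph{root request}. The \emph{options} of $(\lambda,q,b)$ are the pairs
$(\mu,q')$ of a slot $\mu$ and a control $q'\in\Next_b(q)$. The options of the
root are the pairs $(\mu,q_0)$. Number the options of $\rho$ from $1$ to $J$,
where $0\le J\le2\Lambda$. For $j\le J$, a variable $p_{\rho,j}$ says that
option $j$ is chosen. For $j\le J+1$, a variable $v_{\rho,j}$ says that some
option numbered at least $j$ is chosen.

For $\rho=(\lambda,q,b)$ we have the following clauses, where $j\le J$ and
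$(\mu,q')$ is option $j$.
\begin{align}
&c_{\lambda,q}\to v_{\rho,1}\tag{C1}\\
&v_{\rho,j}\to p_{\rho,j}\vee v_{\rho,j+1},\qquad\text{and the unit clause }
\neg v_{\rho,J+1}\tag{C2}\\
&p_{\rho,j}\to c_{\mu,q'}\tag{C3}\\
&p_{\rho,j}\wedge y_{\lambda,i,a}\to y_{\mu,i,h_{q,i}(a)}
\qquad\text{for all $i\le k$ and $a\in Z$}\tag{C4}
\end{align}
The right-hand side of (C4) is false if $h_{q,i}(a)$ is undefined. For the
root request, (C1) is the unit clause $v_{\rho,1}$, (C2) and (C3) are
unchanged, and (C4) is $p_{\rho,j}\to y_{\mu,i,z^0_i}$ for all $i$.
Tautologies are omitted.

There are $O(\Lambda|Q|)$ requests, each with $O(k\Lambda|Z|)$ clauses. For
each slot $\lambda$, the variables $y_{\lambda,i,a}$ form one group. Every
other variable is a group by itself.

\subsection{Part 2: The Refutation}
Write $Y(\lambda,z)=\bigvee_{i\le k}\neg y_{\lambda,i,z_i}$. We go through the
losing sequence. For each member $(q,z)$ and each slot $\lambda$ we derive
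\begin{equation}\label{eq:excluded}
\neg c_{\lambda,q}\vee Y(\lambda,z).
\end{equation}
Choose $b$ such that all $b$-successors of $(q,z)$ occur earlier, and let
$\rho=(\lambda,q,b)$.

First we derive $\neg p_{\rho,j}\vee Y(\lambda,z)$ for each option
$j=(\mu,q')$. If some $h_{q,i}(z_i)$ is undefined, this is a weakening of
(C4). Otherwise the successor $(q',z')$ occurs earlier, so we already have
$\neg c_{\mu,q'}\vee Y(\mu,z')$. Resolving with (C3) gives
$\neg p_{\rho,j}\vee Y(\mu,z')$. Using (C4), we replace each literal
$\neg y_{\mu,i,z'_i}$ by $\neg y_{\lambda,i,z_i}$, skipping the step if the
two are equal. The derived clauses have width $k+1$.

Next we derive $\neg v_{\rho,j}\vee Y(\lambda,z)$ for $j=J+1,J,\dots,1$. The
first of these is a weakening of (C2). Each further one takes two resolution
steps with (C2), through a clause of width $k+2$. Resolving the last one with
(C1) gives~\eqref{eq:excluded}.

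Once \eqref{eq:excluded} is derived for $s_0$ and all slots, the same steps
for the root request give every $\neg p_{\rho,j}$, then $\neg v_{\rho,1}$, and
then the empty clause. We used $O(k\Lambda)$ clauses for each member and each
slot, and none of them mentions more than three groups. This proves
Theorem~\ref{thm:formula}.

\section{From Closed Sets to Pseudo-Expectations}\label{sec:pe}
A function of the variables of $F$ has \emph{group degree} at most $d$ if it
is a linear combination of products of at most $d$ functions, each of which
depends on a single group. The group degree is at most the degree.

Let $d\ge1$, $D=2d$ and $r=3D$. Consider a block system that has been slowed
down by $r$, and let $P$ be its number of positions. Put
\[
\theta=\frac1{18(2r+1)},\qquad \eta=\frac{\theta}{2D},\qquad
K=\frac{4(r+1)}{\eta},\qquad M=3r\Big\lceil\log_2\frac{4P}{\theta}\Big\rceil .
\]
Note that $K$ is an integer. Let $F$ be the formula of the system with
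\[
\Lambda=(M+D)(1+Kr^2)=O\big(d^6\log(dP)\big)
\]
slots. In particular, $\Lambda>r$. This section proves the following.

\begin{theorem}\label{thm:pe}
If the system has a closed set, then there is a linear functional $\pE$ on the
functions of the variables of $F$ such that
\begin{itemize}
\item $\pE[1]=1$;
\item $\pE[f^2]\ge0$ for every $f$ of group degree at most $d$;
\item $\pE[\chi_Cf]=0$ for every clause $C$ of $F$ and every $f$ of group
degree at most $2d$.
\end{itemize}
In particular, level $d$ is feasible for $F$.
\end{theorem}

Fix a closed set $S$. For each $t\in S$ and each $b$, choose a $b$-successor
$\sigma_b(t)\in S$, and draw an arc from $t$ to $\sigma_b(t)$. We say that $s$
is \emph{near} $t$ if there is a path of at most $r$ arcs from $t$ to $s$.
Because of the slowdown, the length of every cycle is a multiple of $r+1$, and
the paths of length $r$ from a given position branch at most once. Hence:
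\begin{equation}\label{eq:slow}
\text{no cycle has length at most $r$, and at most $2r+1$ positions are near
any given $t$.}
\end{equation}

The proof has four parts. We define a family of signed distributions, show
that each of them satisfies the clauses, choose a mixture of them, and prove
that the mixture is nonnegative on squares.

\subsection{Part 1: Signed Distributions on Arrays}
Let $\Omega=\{\Box\}\cup(S\times\{0,1\})$. An \emph{array} assigns a value in
$\Omega$ to every slot. A slot with value $\Box$ has \emph{content} $\Box$. A
slot with value $(s,0)$ or $(s,1)$ has content $s$, and in the second case it
is \emph{marked}. We use three kinds of functions on arrays:
\begin{itemize}
\item $x_{\lambda,t}$ is the indicator that slot $\lambda$ has content
$t\in S\cup\{\Box\}$;
\item $\ell_{\lambda,s}$ is the indicator that slot $\lambda$ has value
$(s,1)$;
\item $\#_\alpha$ is the number of slots with value $\alpha\in\Omega$.
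\end{itemize}
A function on arrays has \emph{slot degree} at most $j$ if it is a sum of
functions that each depend on at most $j$ slots.

For a vector $n\in\mathbb R^S$, define the formal counts
\[
\nu_{(s,1)}=1,\qquad \nu_{(s,0)}=n_s-1,\qquad
\nu_\Box=\Lambda-\sum_{s\in S}n_s .
\]
They add up to $\Lambda$, but they may be negative. Write
$(a)_j=a(a-1)\cdots(a-j+1)$. For an assignment $\tau$ of values to $j$ of the
slots, which uses the value $\alpha$ exactly $j_\alpha$ times, let
\begin{equation}\label{eq:prob}
\Pr\nolimits_n(\tau)=\frac{\prod_{\alpha\in\Omega}(\nu_\alpha)_{j_\alpha}}
{(\Lambda)_j}.
\end{equation}
Giving one more slot the value $\alpha$ multiplies this number by
$(\nu_\alpha-j_\alpha)/(\Lambda-j)$, and these factors add up to $1$. So
\eqref{eq:prob} gives the marginals of a signed measure on arrays of total
mass $1$. Let $\E_n$ denote summation against this measure.

\begin{lemma}\label{lem:basic}
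The functionals $\E_n$ are invariant under permutations of the slots and have
the following properties.
\begin{enumerate}
\item If $g$ has slot degree at most $j$, then $\E_n[g]$ is a polynomial in
$n$ of degree at most $j$.
\item The measure is supported on \emph{proper} arrays, that is, on arrays in
which no two marked slots have the same content.
\item If $g$ has slot degree less than $\Lambda$, then
$\E_n[\#_\alpha\, g]=\nu_\alpha\E_n[g]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Invariance and the first item are clear from \eqref{eq:prob}. The second item
holds because $(1)_j=0$ for $j\ge2$. For the third, we may assume that $g$ is
the indicator of an assignment $\tau$ to $j<\Lambda$ slots. These slots
contribute $j_\alpha\Pr_n(\tau)$. Each of the other $\Lambda-j$ slots
contributes $\Pr_n(\tau)(\nu_\alpha-j_\alpha)/(\Lambda-j)$.
\end{proof}

A \emph{guarded monomial} is a product of functions $x_{\lambda,t}$ and
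$\ell_{\mu,s}$ with the following property: for each factor $\ell_{\mu,s}$,
either $s=s_0$, or there is a factor $x_{\lambda,t}$ with an arc from $t$ to
$s$. Products of guarded monomials are guarded. The next lemma says that they
cannot see positions far from the support of $n$.

\begin{lemma}\label{lem:guard}
Let $g$ be a guarded monomial with at most $r$ factors, and let
$A=\{s:n_s\ne0\}$. If $\E_n[g]\ne0$, then every position mentioned in $g$ is
near some element of $A\cup\{s_0\}$.
\end{lemma}
\begin{proof}
Since $g\ne0$, it prescribes the contents of some slots and requires some of
them to be marked. Suppose that $s\notin A$ is mentioned in $g$, but in no
factor $\ell_{\mu,s}$. Let $j\ge1$ be the number of slots that are required to
have content $s$. Summing \eqref{eq:prob} over the ways to mark these slots
produces the factor
\[
(n_s-1)_j+j\,(n_s-1)_{j-1}=(n_s)_j=0,
\]
contrary to $\E_n[g]\ne0$.

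So every mentioned position outside $A\cup\{s_0\}$ occurs in a factor $\ell$,
and therefore has an incoming arc from another mentioned position. Follow such
arcs backwards. At most $r$ positions are mentioned, so by \eqref{eq:slow}
none is repeated. Hence we reach $A\cup\{s_0\}$ in fewer than $r$ steps.
\end{proof}

\subsection{Part 2: The Clauses}
We express the variables of $F$ as functions on arrays. Let $c_{\lambda,q}$ be
the sum of $x_{\lambda,t}$ over the $t\in S$ with control $q$. Let
$y_{\lambda,i,a}$ be the sum of $x_{\lambda,t}$ over the $t\in S$ with $i$-th
block $a$. For $\rho=(\lambda,q,b)$ and its option $j=(\mu,q')$, let
\[
p_{\rho,j}=\sum_t x_{\lambda,t}\,\ell_{\mu,\sigma_b(t)},
\]
where $t$ ranges over the members of $S$ with control $q$ for which
$\sigma_b(t)$ has control $q'$. For the root request, let
$p_{\rho,j}=\ell_{\mu,s_0}$. In both cases, let
$v_{\rho,j}=\sum_{j'\ge j}p_{\rho,j'}$.

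On a proper array, each request has at most one chosen option, so all these
functions take values in $\{0,1\}$. Thus every function $f$ of the variables
of $F$ becomes a function on proper arrays, and $\E_n[f]$ is defined.

A function of one Boolean variable is affine in that variable. A function of
the group $\{y_{\lambda,i,a}\}_{i,a}$ is a linear combination of the
$x_{\lambda,t}$. Therefore, if $f$ has group degree at most $j$, then on
proper arrays it agrees with a linear combination of guarded monomials with at
most $2j$ factors.

\begin{lemma}\label{lem:clauses}
For every $n$, every clause $C$ of $F$ and every $f$ of group degree at most
$2d$, we have $\E_n[\chi_Cf]=0$.
\end{lemma}
\begin{proof}
Every proper array satisfies (C2), by the definition of $v_{\rho,j}$. It also
satisfies (C3) and (C4). Indeed, $p_{\rho,j}=1$ implies that slot $\mu$ holds
a successor, with control $q'$, of the position in slot $\lambda$, whose
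control is $q$. For the root request, it implies that slot $\mu$ holds $s_0$.

For a clause (C1), we have
\[
\chi_C=\sum_{t\text{ with control }q}x_{\lambda,t}
\big(1-\#_{(\sigma_b(t),1)}\big),\qquad\text{or}\qquad
\chi_C=1-\#_{(s_0,1)}\quad\text{for the root.}
\]
On proper arrays, $x_{\lambda,t}f$ agrees with a function of slot degree at
most $4d+1<\Lambda$. As $\nu_{(s,1)}=1$ for all $s$, the claim follows from
Lemma~\ref{lem:basic}(3).
\end{proof}

Let $V$ be the space of functions on arrays spanned by the guarded monomials
with at most $D$ factors. To prove Theorem~\ref{thm:pe}, it remains to find a
convex combination $\pE$ of the functionals $\E_n$ such that $\pE[f^2]\ge0$
for all $f\in V$.

\subs ection{Part 3: The Mixture}
We choose the support of $n$ and its nonzero entries separately.

\paragraph*{The entries.}
Let $\mathcal G=\{1+Kj^2:0\le j\le r\}$. For a univariate polynomial $g$, let
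$\avg g$ be its average over $\mathcal G$.

\begin{lemma}\label{lem:grid}
There are numbers $\gamma_0,\dots,\gamma_r\in[-4/K,\,2]$ such that
$g(0)=\sum_j\gamma_j\,g(1+Kj^2)$ for all $g$ of degree at most $r$.
Consequently, on such polynomials, the functional
$g\mapsto g(0)+\eta\avg g$ is a nonnegative combination of evaluations at
points of $\mathcal G$.
\end{lemma}
\begin{proof}
By Lagrange interpolation,
$\gamma_0=\prod_{i=1}^r\big(1+\frac1{Ki^2}\big)\in[1,2]$. For $j\ge1$,
\[
|\gamma_j|=\frac1{Kj^2}\prod_{\substack{1\le i\le r\\ i\ne j}}
\frac{1+Ki^2}{K|i^2-j^2|}
\le\frac{\gamma_0}{K}\prod_{\substack{1\le i\le r\\ i\ne j}}
\frac{i^2}{|i^2-j^2|}
=\frac{\gamma_0}{K}\cdot\frac{2\,(r!)^2}{(r-j)!\,(r+j)!}\le\frac4K .
\]
The second claim follows from $\eta/(r+1)=4/K$.
\end{proof}

\paragraph*{The support.}
A subset $A_0$ of $A\subseteq S$ \emph{generates} $A$ if the elements of
$A\setminus A_0$ can be listed so that each is near $s_0$, near an element of
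$A_0$, or near an earlier element of the list. Let $\kappa(A)$ be the least
size of a generating subset, and define the weight
\[
w(A)=\theta^{|A|}P^{-\kappa(A)} .
\]

\begin{lemma}\label{lem:weights}
The weights have the following three properties.
\begin{enumerate}
\item \emph{Insertion:} If $s$ is near an element of $A\cup\{s_0\}$, then
$w(A\cup\{s\})\ge\theta\,w(A)$.
\item \emph{Small sets:} $w(A)\ge(\theta/P)^{|A|}$.
\item \emph{Large sets:} $\sum_{|A|>M}w(A)\le2^{-M}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first item, any subset that generates $A$ also generates $A\cup\{s\}$.
The second item follows from $\kappa(A)\le|A|$.

For the third, let $\beta=2r+1$, and count the sets with $|A|=j\ge1$ and
$\kappa(A)=i$. There are at most $P^i/i!$ choices of a generating subset
$A_0$. Explore $A$ with a queue that initially holds $s_0$ and the elements of
$A_0$. When $t$ leaves the queue, record which of the at most $\beta$
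positions near $t$ are new elements of $A$, and append them. At most $j+1$
entries pass through the queue. So the record is a choice of $j-i$ out of
$(j+1)\beta$ cells, and together with $A_0$ it determines $A$. Hence
\[
\sum_{|A|=j}w(A)\le\theta^j\sum_{i=0}^j\frac{((j+1)\beta)^{j-i}}{i!\,(j-i)!}
=\frac{\theta^j(1+(j+1)\beta)^j}{j!}\le(9\beta\theta)^j=2^{-j},
\]
where we used $1+(j+1)\beta\le3j\beta$ and $j!\ge(j/3)^j$. Now sum over $j>M$.
\end{proof}

Let $\mathcal G^A$ be the set of vectors $n$ with $n_s\in\mathcal G$ for
$s\in A$ and $n_s=0$ for $s\notin A$. We define $\pE$ as the expectation of
$\E_n$, where $A\subseteq S$ is drawn with probability proportional to $w(A)$,
and then $n$ is drawn uniformly from $\mathcal G^A$.

\subsection{Part 4: Positivity}
\paragraph*{Step 1: Reducing to almost symmetric functions.}
Suppose that the quadratic form $f\mapsto\pE[f^2]$ takes a negative value on
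$V$. Permutations of the slots preserve the space $V$, this form, and the
standard inner product of functions on arrays. So they commute with the
orthogonal projection onto the sum of the negative eigenspaces of the form.

One of the guarded monomials that span $V$ has a nonzero projection $f$. After
renaming slots, this monomial mentions only the slots $1,\dots,D$. Then
$f\in V$ is invariant under all permutations of the other slots, and
$\pE[f^2]<0$. It therefore suffices to prove $\pE[f^2]\ge0$ for functions
$f\in V$ with this invariance.

Fix such an $f$. The products $X=\prod_{\lambda\le D}x_{\lambda,t_\lambda}$,
taken over all $t_1,\dots,t_D\in S\cup\{\Box\}$, add up to $1$. So we may fix
one of them and prove $\pE[Xf^2]\ge0$. Define
\[
U=\{t_1,\dots,t_D\}\cap S,\qquad \Phi(n)=\E_n[Xf^2],\qquad
\phi(A)=\frac1{|\mathcal G^A|}\sum_{n\in\mathcal G^A}\Phi(n).
\]
Our goal is now
\begin{equation}\label{eq:goal}
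\sum_{A\subseteq S}w(A)\,\phi(A)\ge0 .
\end{equation}

\paragraph*{Step 2: Three properties of $\Phi$.}
Say that $A$ \emph{covers} $U$ if every element of $U$ is near some element of
$A\cup\{s_0\}$. We claim:
\begin{enumerate}
\item[(a)] $\Phi$ is a polynomial of degree at most $r$.
\item[(b)] If $A$ does not cover $U$, then $\phi(A)=0$.
\item[(c)] If $U\subseteq A$ and $|A\setminus U|\le M$, then $\Phi\ge0$ on
$\mathcal G^A$.
\end{enumerate}
The function $Xf^2$ is a linear combination of guarded monomials with at most
$3D=r$ factors, each of which mentions all of $U$. So (a) follows from
Lemma~\ref{lem:basic}(1), and (b) follows from Lemma~\ref{lem:guard}.

For (c), let $\tau$ range over the assignments to the first $D$ slots that
have the contents $t_1,\dots,t_D$. On the arrays that extend $\tau$, the
function $f$ has slot degree at most $D$ and is symmetric in the remaining
slots. Hence it equals a polynomial $f_\tau$ of degree at most $D$ in the
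counts $\#_\alpha$. (Averaging the indicator of a partial assignment over all
permutations gives a multiple of a product of falling factorials of counts.)
Since $3D<\Lambda$, repeated use of Lemma~\ref{lem:basic}(3) replaces every
count by its formal value. This gives
\[
\Phi(n)=\sum_\tau\Pr\nolimits_n(\tau)\,f_\tau(\nu)^2 .
\]
The only formal counts that occur in $\Pr_n(\tau)$ are $\nu_\Box$ and
$\nu_{(s,0)},\nu_{(s,1)}$ for $s\in U$. These are nonnegative integers, because
$n_s\ge1$ on $U$ and $\sum_sn_s\le(M+D)(1+Kr^2)=\Lambda$. So
$\Pr_n(\tau)\ge0$, which proves (c).

\paragraph*{Step 3: The small sets.}
Fix $A'\subseteq S\setminus U$ with $|A'|\le M$. We claim that
\begin{equation}\label{eq:small}
\sum_{B\subseteq U}w(A'\cup B)\,\phi(A'\cup B)\ \ge\
\tfrac13\,w(A'\cup U)\,\phi(A'\cup U)\ \ge\ 0 .
\end{equation}
Write $\phi_B=\phi(A'\cup B)$. Let $w_B=w(A'\cup B)$ if $A'\cup B$ covers $U$,
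and let $w_B=0$ otherwise. By (b), the left-hand side of \eqref{eq:small} is
$\sum_Bw_B\phi_B$. Supersets of covering sets are covering, so
Lemma~\ref{lem:weights}(1) gives
\begin{equation}\label{eq:insert}
w_{B\setminus C}\le\theta^{-|C|}\,w_B\qquad\text{for all }
C\subseteq B\subseteq U .
\end{equation}

Let $\psi_B=\sum_{C\subseteq U\setminus B}\eta^{|C|}\phi_{B\cup C}$. This
number is obtained from $\Phi$ by applying $\avg$ in each variable of
$A'\cup B$, applying $g\mapsto g(0)+\eta\avg g$ in each variable of
$U\setminus B$, and setting all other variables to zero. By (a) and
Lemma~\ref{lem:grid}, it is a nonnegative combination of values of $\Phi$ on
$\mathcal G^{A'\cup U}$. So $\psi_B\ge0$ by (c).

M\"obius inversion gives
$\phi_B=\sum_{C\subseteq U\setminus B}(-\eta)^{|C|}\psi_{B\cup C}$, and hence
\[
\sum_{B\subseteq U}w_B\phi_B
=\sum_{B\subseteq U}\psi_B\sum_{C\subseteq B}(-\eta)^{|C|}w_{B\setminus C}.
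\]
By \eqref{eq:insert}, the inner sum is at least
\[
w_B\Big(2-\big(1+\tfrac\eta\theta\big)^{|B|}\Big)\ \ge\
w_B\Big(2-\big(1+\tfrac1{2D}\big)^{D}\Big)\ \ge\ \frac{w_B}3 .
\]
Thus all terms of the outer sum are nonnegative. Keeping only $B=U$ proves
\eqref{eq:small}, since $\psi_U=\phi_U$ and $A'\cup U$ covers $U$.

\paragraph*{Step 4: The large sets.}
Let $\phi^*=\max\{\phi(W\cup U):W\subseteq S,\ |W|\le r\}$. Since $M\ge r$, we
have $\phi^*\ge0$ by (c). Sum \eqref{eq:small} over all $A'$, and on the right
keep only a term that attains $\phi^*$. By Lemma~\ref{lem:weights}(2),
\begin{equation}\label{eq:mainpart}
\sum_{|A\setminus U|\le M}w(A)\,\phi(A)\ \ge\
\frac13\Big(\frac\theta P\Big)^{r+D}\phi^*\ \ge\
\Big(\frac{\theta}{4P}\Big)^{2r}\phi^* .
\end{equation}

For the remaining sets, a crude bound on $\phi$ is enough. Let $|W|\le r$.
Apply the interpolation formula of Lemma~\ref{lem:grid} in the variables of
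$U\setminus W$. Its coefficients are at most $2$ in absolute value, so (c)
yields
\[
|\phi(W)|\le(2r+2)^D\,\phi(W\cup U)\le\theta^{-r}\phi^* .
\]
Consider a monomial in $n$ whose set of variables is $W$. Its average over
$\mathcal G^A$ is a constant if $W\subseteq A$, and is zero otherwise. So by
(a), there are numbers $\hat\phi(W)$ such that
\[
\phi(A)=\sum_{W\subseteq A,\ |W|\le r}\hat\phi(W)\qquad\text{for all }A .
\]
By M\"obius inversion, $|\hat\phi(W)|\le2^r\theta^{-r}\phi^*$. There are at
most $(2P)^r$ sets $W$, so $|\phi(A)|\le(4P/\theta)^r\phi^*$ for every $A$.
Lemma~\ref{lem:weights}(3) and the choice of $M$ now give
\[
\sum_{|A\setminus U|>M}w(A)\,|\phi(A)|\ \le\
2^{-M}\Big(\frac{4P}\theta\Big)^{r}\phi^*\ \le\
\Big(\frac{\theta}{4P}\Big)^{2r}\phi^* .
\]
Together with \eqref{eq:mainpart}, this proves \eqref{eq:goal}, and hence
Theorem~\ref{thm:pe}.

\section{Putting It All Together}\label{sec:fin}
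\paragraph*{The reduction.}
Let $\Pi$ be a relation program over $H$ bits with a variable $R$, and let
$k\le H$ and $\Delta\ge1$. We construct a formula $F(\Pi,k,\Delta)$ in three
steps.
\begin{enumerate}
\item Build the block system of Lemma~\ref{lem:block} with $k$ blocks.
\item Slow it down by $6\Delta$.
\item Write down its formula, with the number of slots that
Section~\ref{sec:pe} prescribes for level $\Delta$.
\end{enumerate}
If $0^H\in\sem R$, the formula has a refutation of width $k+2$, by
Theorem~\ref{thm:formula}. Otherwise level $\Delta$ is feasible, by
Theorem~\ref{thm:pe}. The size of the formula is
\begin{equation}\label{eq:size}
N=O\Big(k\,\Delta^{13}\,|\Pi|\,\big(H+\log(\Delta|\Pi|)\big)^2\,2^{H/k}\Big).
\end{equation}
A multitape Turing machine can list the clauses with nested counters. Each
clause takes one scan of $\Pi$ and some arithmetic on indices.

\subsection{Proof of Theorem~\ref{thm:main}}
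Let $k=d-2\ge2$. We may assume $\epsilon\le1$. There is an absolute constant
$c_0$ such that, for every polynomial-time machine, the program of
Theorem~\ref{thm:bm} is computed in time $O(m^{c_0})$. Choose an integer
$e\ge\max\{c_0+1,\ 16k^2/\epsilon\}$, and let $\delta=1/e$.

Suppose that some machine distinguishes the two cases in time
$O(N^{k-\epsilon})$. By the time hierarchy theorem~\cite{HS66}, some language
is decidable by a multitape Turing machine in time $O(m^e)$, but not in time
$O(m^{e-1})$. Given an input of length $m$, compute the program $\Pi$ of
Theorem~\ref{thm:bm} for this language, and run the distinguisher on
$F(\Pi,k,m)$.

We have $2^H=O(m^e)$ and $|\Pi|=O(m\log m)$, so \eqref{eq:size} gives
$N=O(m^{15+e/k})$. For large $m$ we have $m\le N\le m^e$, and hence
$N^\delta\le m$. So members of the language lead to the first case and
non-members to the second. Short inputs are handled by a table.

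\paragraph*{The running time.}
\begin{itemize}
\item Computing $\Pi$ takes time $O(m^{c_0})=O(m^{e-1})$.
\item Writing the formula takes time $O(m^{17+e/k})$. This is $O(m^{e-1})$,
since $k\ge2$ and $e\ge64$.
\item The distinguisher takes time $O(m^{(15+e/k)(k-\epsilon)})$. The exponent
is at most $e+15k-e\epsilon/k\le e-1$.
\end{itemize}
So the language is decided in time $O(m^{e-1})$, a contradiction. \qed

\begin{remark}
Here the sharp address length of~\cite{BM26} matters. Addresses of $c\log T$
bits would give only the exponent $(d-2)/c$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:approx}}
Take a language in $\mathsf{EXPTIME}$ and an input of length $m$.
Theorem~\ref{thm:bm} gives, in polynomial time, a program $\Pi$ over $H$ bits.
Let $B=m+H+|\Pi|+2$, and construct $F(\Pi,H,B^{19})$. By \eqref{eq:size}, its
size is $N=O(B^4\cdot B^{13\cdot19})=O(B^{251})$. So the construction takes
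polynomial time, and $N^{1/14}\le B^{18}$ for large $m$.

By Lemma~\ref{lem:width}, the least infeasible level is at most the least
resolution width. For members of the language, both numbers are at most $B$.
For non-members, both exceed $B^{19}\ge B\cdot N^{1/14}$. \qed

\subsection{Proof of Theorem~\ref{thm:auto}}
A \emph{term} is a product of factors $v$ and $1-v$, where $v$ ranges over
variables. An \emph{SoS refutation} is an identity of functions on Boolean
assignments of the form
\begin{equation}\label{eq:refutation}
-1=\sum_if_i^2+\sum_Cg_C\,\chi_C ,
\end{equation}
where $C$ ranges over the clauses, and the $f_i$ and $g_C$ are written as
linear combinations of terms. Allowing both kinds of factors is the usual
convention of twin variables. Our argument works whether size is measured in
terms or in bits.

Let $G$ be a 3-CNF formula with variables $u_1,\dots,u_H$, and let $m$ be its
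number of clauses plus $H$. Define a relation program $\Pi$ by
\[
R_j:=R_{j+1}\langle j\leftarrow0\rangle\vee R_{j+1}\langle j\leftarrow1\rangle
\quad(1\le j\le H),\qquad R_{H+1}:=G,\qquad R=R_1,
\]
with a fresh variable for every subexpression. Then $|\Pi|=O(m)$, and
$0^H\in\sem R$ iff $G$ is satisfiable. Let $F=F(\Pi,H,m)$, which has
polynomial size.

\paragraph*{Lifting.}
Following~\cite{dR21}, we turn $F$ into a 6-CNF formula $\widehat F$. Each
group gets a \emph{selector} variable, and each variable $v$ gets two copies
$v^0,v^1$. Let $C$ be a clause, and let $\xi$ assign a bit to each group that
$C$ mentions. The clause $C^\xi$ says that if these selectors have the values
$\xi$, then $C$ holds for the selected copies. The formula $\widehat F$
consists of all $C^\xi$ with $C$ in $F$.

\paragraph*{If $G$ is satisfiable.}
Following one satisfying assignment gives a losing sequence that uses each
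variable of $\Pi$ at most once. After the slowdown it has length $O(m^2)$. By
Theorem~\ref{thm:formula}, $F$ has a resolution refutation of polynomial size
with at most three groups per clause.

Each inference of a clause $C$ lifts to $O(1)$ inferences that derive all
clauses $C^\xi$. Indeed, we repeat the inference for every extension of $\xi$
to the groups of the premises, and then resolve away the extra selectors. So
$\widehat F$ has a resolution refutation of polynomial length $L$.

This gives a small SoS refutation in the standard way~\cite{ALN16}. For a
resolvent $C$ of $C_1$ and $C_2$, the function
$\chi_{C_1}+\chi_{C_2}-\chi_C$ is a sum of at most $2|C|$ terms. The same
holds for $\chi_{C_1}-\chi_C$ if $C$ is a weakening of $C_1$. Unfolding these
identities from the empty clause writes $-1$ as a linear combination of the
functions $\chi_C$ with $C$ in $\widehat F$, plus a combination of terms with
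nonnegative integer coefficients. All coefficients have polynomially many
bits. Each term is its own square, and each nonnegative integer is a sum of
four squares. So $\widehat F$ has an SoS refutation with polynomially many
bits.

\paragraph*{If $G$ is unsatisfiable.}
Suppose that $\widehat F$ has a refutation \eqref{eq:refutation} with fewer
than $(4/3)^m$ terms. Set each selector uniformly at random, and set all
unselected copies uniformly at random. Up to renaming, this turns $\widehat F$
into $F$.

If a term contains a copy of a variable from some group, then the choices in
that group make the term zero with probability at least $1/4$. Different
groups are independent. By the union bound, some restriction kills every term
that contains copies from more than $m$ groups. What remains is an identity
\eqref{eq:refutation} for $F$ in which all $f_i$ and $g_C$ have group degree
at most $m$. Applying the functional of Theorem~\ref{thm:pe} gives $-1\ge0$,
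which is absurd.

\paragraph*{Deciding satisfiability.}
Run an automating algorithm on $\widehat F$ for the polynomial number of steps
that suffices when $G$ is satisfiable. For large $m$, it outputs a refutation
within this time iff $G$ is satisfiable. Hence $\mathsf P=\mathsf{NP}$. \qed

\section{Conclusion}
Deciding the $d$-th level of the sum-of-squares hierarchy takes deterministic
time $N^{\Omega(d)}$, and so does every test between width-$d$ resolution and
polynomially many levels of SoS. The exponent comes from the short addresses
of~\cite{BM26}. The gap comes from Theorem~\ref{thm:pe}: in low degree, SoS
cannot prove that a slowly branching closed set is too large to be written
down.

Our time bounds have three limitations. They concern deterministic algorithms.
They concern exact feasibility, and say nothing about solvers that tolerate an
inverse polynomial violation of the constraints. Finally, they determine the
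exponent only up to a constant factor. In particular, the level-$d$ relaxation
has about $N^{2d}$ unknowns, and we leave open whether the lower bound can be
raised to match this number.

\subsection*{AI Methodology}
This paper was produced by an AI model. Its proofs have not been refereed or
formally verified.

\end{document}
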